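\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbf B^2}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\VV}{\mathbf V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Finiteness for fibered ball quotients]
{A Finiteness Theorem\\ for Fibered Ball Quotient Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compact ball quotient surfaces admitting a genus-$g$
fibration over a curve of genus $b$ lie in finitely many commensurability
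classes.  The lattices are not assumed arithmetic, and no bound is placed on
the volume, the injectivity radius or the number of singular fibers.  More
precisely, once the Euler characteristic exceeds $C_g(b+1)$, the fundamental
group of a fiber has only finitely many possible images in $\PU(2,1)$, up to
conjugacy.  As an application, a holomorphic genus-$g$ Lefschetz fibration on
a ball quotient has at most $C'_g(b-1)$ singular fibers if $b\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{ball quotient} is a compact complex surface $X=\Gamma\backslash\BB$,
where $\Gamma$ is a torsion-free lattice in $G=\PU(2,1)$.  Some of these
surfaces admit a \emph{fibration}, that is, a holomorphic map $f:X\to B$ with
connected fibers onto a smooth curve.  The Albanese map of the
Cartwright--Steger surface is a fibration of genus $19$ over an elliptic curve
\cite{CKY}.  Baykur, Stipsicz and Szab\'o \cite{BSS} recently determined its
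monodromy, together with that of some genus-$4$ examples over a curve of genus
$2$.  Forgetful maps between Deligne--Mostow quotients give further examples,
some of them nonarithmetic \cite{Deraux}.

Liu \cite{Liu} showed that a fibration on a ball quotient always has singular
fibers.  Their number is not bounded by the genera of the fiber and the base:
pulling back the Cartwright--Steger fibration by isogenies makes it as large
as we like, and the volume grows with it.  All these pullbacks are
commensurable, however.  The problem considered here is whether fixing the two
genera always leaves finitely many commensurability classes.

\subsection{Main result}

The \emph{fiber group} of $f$ is the image $N\subset\Gamma$ of the fundamental
group of a smooth fiber.  Commensurability is understood up to conjugation in
$G$, and $e(X)$ is the topological Euler characteristic.

\begin{theorem}[Finiteness for fibered ball quotients]\label{thm:main}
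Let $g\ge2$.
\begin{enumerate}
\item[\textup{(i)}] For each $b\ge0$, the ball quotients admitting a genus-$g$
fibration over a curve of genus $b$ lie in finitely many commensurability
classes.  Their fiber groups lie in finitely many conjugacy classes of
subgroups of $G$.
\item[\textup{(ii)}] There is a constant $C_g$ such that both conclusions also
hold for the collection of all genus-$g$ fibrations, over curves of any genus
$b$, that satisfy
\[
 e(X)>C_g(b+1).
\]
\end{enumerate}
\end{theorem}

The fibers may be nonreduced or multiple, with arbitrary singularities.
Section~\ref{sec:applications} draws the consequences for fibrations without
multiple fibers, and in particular for Lefschetz fibrations.  For fixed $g$
and $b\ne1$ only finitely many surfaces occur, while for $b=1$ there are
finitely many fibrations up to unramified base change.

The corresponding problem for hyperbolic $3$-manifolds fibering over the
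circle goes back to Bowditch, Maclachlan and Reid \cite{BMR}, who proved
finiteness for noncompact arithmetic bundles with a given fiber.  Biringer and
Souto \cite{BiS} treated closed arithmetic manifolds with injectivity radius
bounded below.  The closed arithmetic case was settled by Cheetham-West, Lee
and Miller \cite{CLM}; see also Zevenbergen \cite{Zev}.  These commensurability
results assume arithmeticity, and Theorem~\ref{thm:main} does not.  The
nonarithmetic lattices in $G$ have not been classified, and it is unknown
whether they form finitely many commensurability classes; see \cite{DPP,Yu}
for examples.  The classical finiteness theorems do not apply either, since
Wang's \cite{Wang} requires a volume bound and Arakelov's \cite{Arakelov}
fixes the base curve and the critical values.

We do not prove finiteness when $g$ alone is fixed.
Section~\ref{sec:remaining} describes the case that remains.

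\subsection{Structure of the proof}

Let $\fg$ be the Lie algebra of $G$.  The spaces $H^1(F,\fg)$ attached to the
smooth fibers form a local system $\VV$ on the punctured base.  By
Theorem~\ref{thm:recognition}, it is enough to find a fiber with no short
geodesics at which the loops of bounded length have no common invariant vector
in $\VV$.

Sections~\ref{sec:diameter} and~\ref{sec:discs} produce disjoint discs in $B$,
in number proportional to $e(X)$, over which $f$ has uniformly bounded
geometry.  The main difficulty is that $X$ may have short geodesics, and we
handle it by a volume computation in Margulis tubes.  In
Section~\ref{sec:rigidity} an invariant vector gives a subharmonic function
whose Laplacian has definite mass on each of these discs.  When $b$ is small
compared with $e(X)$, some region of the base contains too many discs for such
a function to exist.

\section{Ball quotients and their fiber groups}\label{sec:setup}

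We give $\BB$ the metric of holomorphic sectional curvature $-4$, and
hyperbolic Riemann surfaces the metric of curvature $-1$.  The open
$r$-neighborhood of a set $A$ is written $U_r(A)$.  The letters $c$ and $C$
denote positive constants that may change from line to line.  They depend only
on $g$ unless a subscript indicates otherwise.

\begin{proposition}\label{prop:known}
Let $f:X\to B$ be a genus-$g$ fibration on a ball quotient, with $B$ of genus
$b$.
\begin{enumerate}
\item[\textup{(i)}] The volume of $X$ is a fixed multiple of $K_X^2=3e(X)$,
and the area of a fiber $F$ is a fixed multiple of $K_X\cdot F=2g-2$.  Only
finitely many ball quotients have volume below a given bound \cite{Wang}.
\item[\textup{(ii)}] The fiber group $N$ is normal in $\Gamma$.  If there are
no multiple fibers, then $\Gamma/N=\pi_1(B)$ \cite{CKO}.
\item[\textup{(iii)}] The number of critical values of $f$ is at most
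$e(X)-4(g-1)(b-1)$ \cite[Sect.~III.11]{BHPV}.
\item[\textup{(iv)}] A holomorphic map from a hyperbolic Riemann surface to
$X$ is $1$-Lipschitz, by the Schwarz lemma.  So is a holomorphic map to
Teichm\"uller space with the Teichm\"uller metric \cite{Royden}.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:normalizer}
The fiber group $N$ has trivial centralizer in $G$ and fixes no nonzero vector
of $\fg$.  Its normalizer is a lattice, so $N$ determines the commensurability
class of $\Gamma$.  A given $X$ has only finitely many fibrations of genus
$g$.
\end{lemma}

\begin{proof}
A compact curve does not lift to $\BB$, so $N$ is nontrivial, hence infinite.
By Borel density, the Lie algebra of its Zariski closure is a nonzero ideal of
$\fg$.  Thus $N$ is Zariski dense, which gives the first assertion.  The
identity component of the normalizer centralizes the discrete group $N$.  The
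normalizer is therefore discrete, and it contains $\Gamma$.

By the Hodge index theorem, only finitely many numerical classes satisfy
$F^2=0$ and $K_X\cdot F=2g-2$.  The class of a fiber determines the fibration.
\end{proof}

Let $B^\circ\subset B$ be the complement of a finite set containing the
critical values, large enough that $B^\circ$ is hyperbolic.  Lengths and areas
on $B^\circ$ refer to its complete hyperbolic metric.  Write $\Ad$ for the
flat bundle on $X$ with fiber $\fg$, and put
\[
 \VV=R^1f_*\Ad\,|_{B^\circ}.
\]
By Lemma~\ref{lem:normalizer} and duality, this real local system has rank
$16(g-1)$.

\section{Recognizing the fiber group from short loops}\label{sec:recognition}

The criterion of this section combines Weil's rigidity theorem with the bound
on monodromy used by Imayoshi and Shiga \cite{IS}.  The \emph{systole} of a
smooth fiber is the length of the shortest closed geodesic in its hyperbolic
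metric.

\begin{theorem}[Finiteness criterion]\label{thm:recognition}
Fix $g\ge2$ and $\delta,L>0$.  Consider the genus-$g$ fibrations on ball
quotients for which there is a point $\beta\in B^\circ$ such that
\begin{enumerate}
\item[\textup{(a)}] the fiber over $\beta$ has systole at least $\delta$;
\item[\textup{(b)}] no nonzero vector of $\VV_\beta$ is invariant under all
loops in $B^\circ$ at $\beta$ of length at most $L$.
\end{enumerate}
Their fiber groups lie in finitely many conjugacy classes in $G$.
\end{theorem}

\begin{proof}
Let $\pi$ be the fundamental group of a closed surface of genus $g$.  By (a)
and Mumford's compactness theorem \cite{Mumford}, we can mark the fiber so
that it lies in a compact subset of Teichm\"uller space depending only on $g$
and $\delta$.  The marking gives a homomorphism $\rho:\pi\to G$ with image
$N$.  The monodromy of a loop of length at most $L$ moves the marked fiber by
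at most $L$, by Proposition~\ref{prop:known}(iv).  By proper discontinuity,
these monodromies form a subset $\mathcal S'$ of a finite set $\mathcal S$ of
mapping classes depending only on $g,\delta,L$.

Fix an automorphism of $\pi$ representing each element of $\mathcal S$.  Let
$\widehat\pi$ be the semidirect product of $\pi$ with the free group on
$\mathcal S'$.  There are finitely many possibilities for this group.  Each
automorphism in question is conjugation by an element of
$\pi_1(f^{-1}(B^\circ))$, so $\rho$ extends to $\widehat\pi\to\Gamma$.  The
extension is unique because $N$ has trivial centralizer.  Consequently each
loop acts on $\VV_\beta=H^1(\pi,\fg)$ in the same way as the corresponding
free generator.  Since $H^0(\pi,\fg)=0$, inflation--restriction and (b) give
$H^1(\widehat\pi,\fg)=0$.

The homomorphisms $\widehat\pi\to G$ with vanishing $H^1$ form a semialgebraic
set, which has finitely many connected components.  By Weil's theorem
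\cite{Weil}, the conjugacy class of each of them is open.  There are therefore
finitely many such classes.
\end{proof}

\section{Bounding the diameters of the fibers}\label{sec:diameter}

A fiber has bounded area, but it can have large diameter if it runs deep into
a Margulis tube.  We show that most points of $X$ are far from all such
fibers.

\subsection{Volumes in Margulis tubes}

Use the Hermitian form
$\langle x,y\rangle=x_2\bar y_2-x_1\bar y_3-x_3\bar y_1$, and represent points
of $\BB$ by vectors with $\langle x,x\rangle=-1$.  Then
$\cosh d(x,y)=|\langle x,y\rangle|$.  Define $s\ge0$ and $t\in\RR$ by
\[
 s=|x_2|^2,\qquad 2x_1\bar x_3=1+s+it.
\]
Here $\sqrt{1+s}$ is the hyperbolic cosine of the distance to the complex line
$x_2=0$.

Every nontrivial $\gamma\in\Gamma$ is conjugate in $G$ to
$\operatorname{diag}(e^\tau,e^{i\phi},e^{-\tau})$, where $\tau>0$ is its
translation length.  Put $\kappa=\cosh\tau-\cos\phi$.  In these coordinates
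$\cosh d(x,\gamma x)=|q|$, where
\begin{equation}\label{eq:q}
 q=-\langle\gamma x,x\rangle
  =\cosh\tau+\kappa s+i\,(t\sinh\tau-s\sin\phi).
\end{equation}
If we normalize $x_3=e^{-r}$ and write $x_2=\sqrt s\,e^{i\vartheta}$, the
volume form is a constant multiple of $dr\,d\vartheta\,ds\,dt$, and $\gamma$
acts by translating $(r,\vartheta)$ by $(\tau,\phi)$.

Let $\gamma_0$ generate a maximal cyclic subgroup of $\Gamma$, with parameters
$(\ell,\phi_0)$.  A region of area $A$ in the $(s,t)$-half-plane defines a
subset of $\langle\gamma_0\rangle\backslash\BB$ of volume $c_0\ell A$, with
$c_0$ an absolute constant.  Write $q_k,\kappa_k$ for the quantities attached
to $\gamma_0^k$, $k\ge1$.  Since \eqref{eq:q} is affine in $(s,t)$, for
measurable $E\subset\CC$ we get
\begin{equation}\label{eq:volume}
 \vol\{q_k\in E\}\le c_0\,a_k\area(E\cap\{\operatorname{Re}q\ge1\}),
 \qquad a_k=\frac{\ell}{\kappa_k\sinh k\ell}\le\frac1{k\kappa_k}.
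\end{equation}

Let $\varepsilon_0$ be a Margulis constant for $\BB$.  The \emph{tube}
$T\subset\langle\gamma_0\rangle\backslash\BB$ consists of the points moved
less than $\varepsilon_0$ by some $\gamma_0^k$.  Taking one tube for each
conjugacy class of maximal cyclic subgroups, we obtain disjoint embedded
subsets of $X$.

\begin{lemma}\label{lem:tube}
There is an absolute constant $\ell_0\in(0,\frac12)$ such that, for
$\ell\le\ell_0$,
\[
 \vol T\ge c\,\ell^{-1/2},\qquad \sum_{k\ell\le1}a_k\le C\vol T.
\]
\end{lemma}

\begin{proof}
Consider the lattice in $\RR^2$ generated by $(\ell,\phi_0)$ and $(0,2\pi)$,
of covolume $2\pi\ell$.  Represent $\gamma_0^k$ by a lattice vector
$v_k=(k\ell,\phi_k)$ with $|\phi_k|\le\pi$.  For $k\ell\le1$, the number
$\kappa_k$ is comparable to $|v_k|^2$.  So $a_k$ is comparable to $w(v_k)$,
where
\[
 w(v)=\frac{\ell}{\tau|v|^2},\qquad v=(\tau,\phi),\quad \tau>0.
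\]
For a small $r_0\in(0,1)$ and a lattice vector $v$ with $\tau>0$ and
$|v|\le r_0$, put
\[
 P_v=\{(s,t):\ 0\le s|v|^2\le r_0^2,\ |t\tau-s\phi|\le r_0\}.
\]
Then $\ell\area P_v=2r_0^3w(v)$.  On $P_v$ we have
$\operatorname{Re}q\le1+Cr_0^2$ and
\[
 \operatorname{Im}q=\frac{\sinh\tau}{\tau}(t\tau-s\phi)+O(s|v|^3)=O(r_0).
\]
Fix $r_0$ so small that these estimates force $|q|<\cosh\varepsilon_0$.  The
points over $P_v$ then belong to $T$, and $w(v)\le C\vol T$.  Minkowski's
theorem gives a nonzero lattice vector with $|v|\le\sqrt{8\ell}$.  For small
$\ell$ it has $|v|\le r_0$ and, after a change of sign, $\tau>0$.  Since
$w(v)\ge\ell/|v|^3$, the first inequality follows.

The terms with $|v_k|>r_0$ satisfy $a_k\le C/k$, so they contribute at most
$C\log(1/\ell)\le C\vol T$.  Since $w(jv)=j^{-3}w(v)$, it remains to bound the
sum of $w(v)$ over primitive $v$ with $\tau>0$ and $|v|\le r_0$.  Up to a
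constant this sum is $\ell\int n(s,t)\,ds\,dt$, where $n(s,t)$ counts the
primitive vectors with $\tau>0$ in the symmetric convex set
\[
 K=\{v:\ |v|\le r_0\,m(s),\ |t\tau-s\phi|\le r_0\},
 \qquad m(s)=\min(1,s^{-1/2}).
\]
The region $n=1$ contributes at most $C\vol T$.  Where $n\ge2$, the lattice
points of $K$ span a polygon, and Pick's formula gives
\[
 \ell\,n\le\area K\le\frac{C\,m(s)}{1+s+|t|}.
\]
In particular $s\le C\ell^{-2/3}$ and $|t|\le C/\ell$ there.  Integrating over
this range gives at most $C\ell^{-1/3}\log(1/\ell)\le C\vol T$.
\end{proof}

Apply \eqref{eq:volume} to $E=\{|q|\le\cosh2\varepsilon\}$, with
$2\varepsilon\le\ell_0$, and sum over $k$ and over the tubes.  The area of
$E\cap\{\operatorname{Re}q\ge1\}$ tends to zero with $\varepsilon$.  Hence
there is an absolute constant $\varepsilon>0$ with
\begin{equation}\label{eq:thin}
 \vol\{x\in X:\operatorname{inj}(x)<\varepsilon\}\le\tfrac14\vol X.
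\end{equation}

\subsection{Long holomorphic annuli}

For $M\ge2$, the \emph{annulus of height $M$} is
$\{|\operatorname{Im}\zeta|<M\}/\ZZ$, and its \emph{middle} is the part where
$|\operatorname{Im}\zeta|\le M-1$.  A holomorphic map from it to $X$ is
\emph{essential} if it is nontrivial on $\pi_1$.  Let $Z(R,M)\subset X$ be the
open $R$-neighborhood of the union of the images of the middles of all
essential annuli of height at least $M$.

\begin{lemma}\label{lem:annuli}
For fixed $R$, the ratio $\vol Z(R,M)/\vol X$ tends to zero as $M\to\infty$,
uniformly in $X$.
\end{lemma}

\begin{proof}
Lift an essential annulus of height $M'\ge M$ to a map $\Phi$ into $\BB$ with
$\Phi(\zeta+1)=\gamma\Phi(\zeta)$, and use the coordinates of \eqref{eq:q}.
Put $y=M'-|\operatorname{Im}\zeta|$.  The hyperbolic metric of the strip is at
most $2|d\zeta|/y$, so $d(\Phi,\gamma\Phi)\le2/y$.  It follows that
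$\tau\le2/M$, and that
\begin{equation}\label{eq:crude}
 \kappa s\le|q|-1\le C/y^2\qquad(y\ge1).
\end{equation}
We improve this to
\begin{equation}\label{eq:fine}
 \kappa s\le C(\kappa^{1/2}+M^{-1})\qquad(y\ge1).
\end{equation}
We may assume $\kappa\le1$.  Put $y_1=\min(M',\kappa^{-1/2})\ge1$.  For
$y\ge y_1$, \eqref{eq:crude} suffices.  For smaller $y$, consider
\[
 \Theta=\log(1+1/s)
 =\log\bigl(2\operatorname{Re}(x_1/x_3)\bigr)-\log|x_2/x_3|^2 .
\]
Unless $s$ vanishes identically on the annulus, $\Theta$ is a positive
superharmonic function there.  By \eqref{eq:crude} and $\kappa y_1^2\le1$, we
have $\Theta\ge c\kappa y_1^2$ where $y=y_1$.  The minimum principle gives
$\Theta\ge c\kappa y_1y$ for $0<y\le y_1$.  Thus
$1/s\ge\Theta\ge c\kappa y_1$ for $1\le y\le y_1$, proving \eqref{eq:fine}.

Moving a distance at most $R$ multiplies $1+s$ by at most $e^{2R}$.  A point
within $R$ of the middle therefore satisfies
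\[
 |q|\le\cosh(2+2R),\qquad
 0\le\operatorname{Re}q-\cosh\tau\le C_R(\kappa^{1/2}+M^{-1}).
\]
Write $\gamma^{\pm1}=\gamma_0^k$.  By \eqref{eq:volume}, such points occupy
volume at most $C_R\,a_k(\kappa_k^{1/2}+M^{-1})$.  Assume $2/M\le\ell_0$ and
fix $\eta\in(0,1)$.  Sum over $k\ell\le2/M$, treating $\kappa_k\le\eta^2$ and
$\kappa_k>\eta^2$ separately.  By Lemma~\ref{lem:tube} and the bound
$a_k\le1/(k\kappa_k)$, the total is at most
\[
 C_R\bigl(\eta+M^{-1}+\eta^{-2}\ell^{1/2}\log(1/\ell)\bigr)\vol T.
\]
Only tubes with $\ell\le2/M$ occur.  Sum over them, let $M\to\infty$, and then
let $\eta\to0$.
\end{proof}

\subsection{The diameter bound}

\begin{proposition}\label{prop:diameter}
There are numbers $J(1),J(2),\ldots$, depending only on $g$, with the
following property.  For every genus-$g$ fibration on a ball quotient $X$,
there is a subset $X'$ with $\vol X'\ge\frac12\vol X$ such that, for
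$x\in X'$,
\begin{enumerate}
\item[\textup{(i)}] $\operatorname{inj}(x)\ge\varepsilon$;
\item[\textup{(ii)}] for every integer $r\ge1$, each fiber meeting $U_r(x)$
has diameter at most $J(r)$ in $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Singular fibers are Hausdorff limits of smooth ones, so it is enough to
consider a smooth fiber $F$.  By the collar lemma \cite[Ch.~4]{Buser}, $F$
contains at most $3g-3$ disjoint annuli as above such that each component of
the complement of their middles has hyperbolic diameter at most $C$.  The
middle of an annulus of height $M$ has diameter at most $CM$, and its boundary
circles have length at most $2$.

If one of these annuli is not essential, its middle lifts to an embedded
holomorphic curve in $\BB$ of area at most $C$.  By Lelong's inequality, a
unit ball centered on this curve and missing its boundary contains area at
least $c$ of it.  So this middle has diameter at most $C$ in $X$, whatever its
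height.  We conclude that there is a constant $C_1=C_1(g)$ with the following
property.  If some middles are removed from $F$, and the remaining essential
annuli have height less than $M$, where $M\ge1$, then every remaining
component has diameter at most $C_1M$ in $X$.

Given $r$, use Lemma~\ref{lem:annuli} to choose
$1=M_0<M_1<\cdots<M_{3g-2}$ successively so that
\[
 \vol Z(r+C_1M_{j-1}+1,\,M_j)\le\frac{2^{-r}}{12g}\vol X.
\]
Remove from $X$ all these sets, for all $r$ and $j$, and the set in
\eqref{eq:thin}.  What remains is $X'$.

Suppose that $x\in X'$ and that $F$ meets $U_r(x)$.  One of the $3g-2$
intervals $[M_{j-1},M_j)$ contains the height of none of the annuli of $F$.
Remove the middles of the essential annuli of height at least $M_j$.  If there
were any, every point of $F$ would be within $C_1M_{j-1}$ of one of them,
contradicting $x\in X'$.  So there are none, and we can take
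$J(r)=C_1M_{3g-2}$.
\end{proof}

\section{Finding regular discs in the base}\label{sec:discs}

A \emph{$\delta$-regular disc} is an open set $D\subset B$ with a
biholomorphism $z$ onto the unit disc such that $f$ has no critical point over
$D$, the fiber over the center $z=0$ has systole at least $\delta$, and
\[
 |d(z\circ f)|\le\delta^{-1}\quad\text{on }f^{-1}(D).
\]

\begin{proposition}\label{prop:discs}
There are $\delta,c,e_0>0$, depending only on $g$, such that $B$ contains at
least $c\,e(X)$ disjoint $\delta$-regular discs whenever $e(X)\ge e_0$.
\end{proposition}

\begin{proof}
We claim that there are $\delta$ and $R_0$, depending only on $g$, such that
if $x\in X'$ and $X\ne U_{R_0}(x)$, then $U_{R_0}(x)$ contains the preimage of
a $\delta$-regular disc.  This implies the proposition.  Indeed, the condition
$X\ne U_{R_0}(x)$ holds when $e(X)$ is large, and a maximal $2R_0$-separated
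subset of $X'$ has at least $c\vol X$ points.

If the claim is false, choose counterexamples $(X_i,f_i,x_i)$ with $R_0=i$ and
$\delta=1/i$.  Since $\operatorname{inj}(x_i)\ge\varepsilon$, a subsequence
converges geometrically to a complete noncompact manifold
$Y=\Gamma_\infty\backslash\BB$.  Each compact subset of $Y$ embeds in $X_i$
for large $i$, by maps whose lifts converge smoothly to the identity of $\BB$.
We use these maps to identify bounded parts of $X_i$ with parts of $Y$.

\medskip
\noindent\textbf{Limits of fibers.}
Regard the fibers as divisors.  Those meeting $U_r(x_i)$ have bounded area and
diameter.  By Bishop's theorem \cite{Bishop}, applied in $\BB$, every sequence
of them has a subsequence converging to a compact connected effective divisor
in $Y$, both as currents and as sets.  Call such a divisor a \emph{limit
fiber}.  Every point of $Y$ lies on one.  We may assume that the fibers
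through $x_i$ converge to a limit fiber $F_0$.

All fibers meeting $U_r(x_i)$ are homologous inside $U_{r+J(r)}(x_i)$.  Hence
every limit fiber has the class of $F_0$ in $H_2(Y,\RR)$, and $F_0^2=0$.
Suppose that a compact irreducible curve $A\subset Y$ had $F_0\cdot A<0$.
Then every limit fiber would contain $A$.  By
Proposition~\ref{prop:diameter}(ii), their diameters would be uniformly
bounded, and $Y$ would be compact.  So $F_0\cdot A\ge0$ for all such $A$.

Since $F_0^2=0$, each component of a limit fiber has intersection number zero
with every limit fiber.  It is therefore contained in every limit fiber that
it meets.  By connectedness, the supports of two limit fibers are equal or
disjoint.  Passing to subsequences, we deduce:
\begin{itemize}
\item[$(*)$] for every neighborhood $W$ of $F_0$ there is a neighborhood $V$
of $F_0$ such that, for large $i$, each fiber of $f_i$ meeting $V$ lies in
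$W$.
\end{itemize}

\medskip
\noindent\textbf{Constructing a coordinate.}
Choose a small holomorphic disc $\Sigma$, transverse to the support of $F_0$
at a smooth point $y_0$, whose closure meets $F_0$ only at $y_0$.  Lifting it
to $\BB$, we can also regard it as a holomorphic disc in $X_i$.  Apply $(*)$
with $\overline W\cap\partial\Sigma=\varnothing$ and with $V$ connected.  For
large $i$, each fiber meeting $V$ cuts on $\Sigma$ a divisor of degree $m$,
where $m$ is the multiplicity of $F_0$ at $y_0$.

Fix a bounded coordinate on $\Sigma$.  The elementary symmetric functions of
this divisor give uniformly bounded holomorphic functions on $V\subset X_i$,
constant on the fibers of $f_i$.  A subsequence converges, with all
derivatives on compact sets, to holomorphic functions on $V\subset Y$.  The
coordinate of a point of $\Sigma\cap V$ is a root of the monic polynomial
attached to that point.  So one of the limits, say $P=\lim P_i$, is
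nonconstant on $\Sigma$ near $y_0$.  Write $P_i=z_i\circ f_i$, with $z_i$
holomorphic on $f_i(V)$.

By $(*)$ and Sard's theorem, we can choose $y_1\in\Sigma$ near $y_0$ so that a
limit fiber $F_1$ through $y_1$ lies in $V$ and $P(y_1)$ is a regular value of
$P$.  The function $P$ is constant on $F_1$, so the support of $F_1$ is a
compact component of a smooth level curve.  After an affine change of $P$, a
neighborhood of $F_1$ is mapped by $P$ onto $\{|z|<2\}$ as a proper submersion
with connected fibers.  For large $i$, the function $P_i$ maps a smaller
neighborhood onto the unit disc in the same way.

Each level curve of $P_i$ in this neighborhood is contained in a fiber of
$f_i$, and is open and closed in it.  It is therefore the whole fiber.  Since
$dP_i\ne0$, the map $f_i$ has no critical point there, and $z_i$ is a
coordinate on a disc in the base of $f_i$.  The derivatives $dP_i$ are
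uniformly bounded.  The central fibers converge smoothly to the support of
$F_1$, so their systoles are bounded below.  We have obtained $\delta$-regular
discs with preimages in $U_{R_0}(x_i)$, where $\delta$ and $R_0$ are
independent of $i$.  This contradicts the choice of the sequence.
\end{proof}

\section{Proving rigidity from the geometry of the base}\label{sec:rigidity}

Assume $e(X)\ge e_0$ and fix the discs of Proposition~\ref{prop:discs}.  Form
$B^\circ$ by removing the critical values and three further points, and
discard any disc containing one of these points.  After increasing $e_0$,
Proposition~\ref{prop:known}(iii) shows that the number $n$ of remaining discs
satisfies
\begin{equation}\label{eq:count}
 n\ge c\,e(X),\qquad \area B^\circ\le Cn.
\end{equation}

\subsection{Flat sections and subharmonic functions}

The bundle $\Ad$ is a polarized real variation of Hodge structure of weight
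zero, with graded pieces
\[
 \Ad^{-1}=T_X,\qquad \Ad^0=\End T_X,\qquad \Ad^1=\Omega^1_X.
\]
Its Higgs field $\Ad^0\to\Ad^{-1}\otimes\Omega^1_X$ is, up to sign, the
tautological isomorphism.

We use the following facts from Deligne's Hodge theory with coefficients; see
\cite[Sect.~2]{Zucker} and \cite{Simpson92,Simpson93}.  The local system $\VV$
is a polarized real variation of weight one, with graded pieces
\[
 E^p=\mathbf R^1f_*\bigl(\Ad^p\to\Ad^{p-1}\otimes\Omega^1_{X/B}\bigr),
 \qquad -1\le p\le2.
\]
Conjugation exchanges $E^p$ and $E^{1-p}$ isometrically.  The Hodge norm of a
class is the least $L^2$ norm of a Dolbeault representative on the fiber.  The
Higgs field $\theta:E^p\to E^{p-1}\otimes\Omega^1_B$ is the connecting
homomorphism obtained by comparing the relative complex with the absolute one.
The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is the Chern
connection of $\bigoplus E^p$.

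Let $u=\sum u^p$ be a nonzero real flat local section of $\VV$, and set
\[
 \sigma=u^{-1},\qquad \varphi=\log|\sigma|^2,\qquad \lambda=\log|u|^2.
\]
Thus $\sigma$ is a holomorphic section of $E^{-1}$, and $\varphi\le\lambda$.
The Schwarz lemma for period maps \cite{GS} bounds $\theta$, relative to the
hyperbolic metric of $B^\circ$, in terms of the Hodge numbers.  Hence
\begin{equation}\label{eq:lipschitz}
 |d\lambda|\le C.
\end{equation}
The next lemma is a quantitative form of the computation behind the theorem of
the fixed part \cite[Sect.~7]{Schmid}.  We regard Laplacians as measures, so
that they are conformally invariant.

\begin{lemma}\label{lem:hodge}
The section $\sigma$ has isolated zeros, and $\varphi$ is subharmonic.  If $u$
is defined on a $\delta$-regular disc, and $dA$ is Lebesgue measure in the
coordinate $z$, then
\[
 \Delta\varphi\ge c\,dA,\qquad \int_{|z|\le1/4}(\lambda-\varphi)\,dA\le C.
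\]
\end{lemma}

\begin{proof}
For $p=0$ the absolute complex is $\End T_X\to T_X\otimes\Omega^1_X$, which is
acyclic.  So $\theta:E^0\to E^{-1}\otimes\Omega^1_B$ is an isomorphism.  Write
it as $H\,dz$ in a local coordinate.  If a $(0,1)$-form $\alpha$ represents a
class in $E^{-1}=H^1(F,T_X|_F)$, then $H^{-1}[\alpha]$ is represented by the
$\End T_X$-valued form $\pm\alpha\otimes d(z\circ f)$.  Taking $\alpha$
harmonic, we see that $\|H^{-1}\|\le C/\delta$ on a $\delta$-regular disc.

Flatness gives $\nabla_z\sigma=-Hu^0$ and $\nabla_{\bar z}u^0=-H^*\sigma$.
Since $H$ is holomorphic,
\begin{equation}\label{eq:bochner}
 \partial_z\partial_{\bar z}|\sigma|^2=|Hu^0|^2+|H^*\sigma|^2,
 \qquad
 \partial_z\partial_{\bar z}\varphi\ge\frac{|H^*\sigma|^2}{|\sigma|^2},
\end{equation}
the second formula holding where $\sigma\ne0$.  As $u$ is real,
$|u|^2=2|u^0|^2+2|\sigma|^2$.  The first expression in \eqref{eq:bochner} is
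therefore positive, so $\sigma$ does not vanish on any open set.  Its zeros
add positive masses to $\Delta\varphi$.  This proves everything except the
integral estimate.

Normalize $|u|=1$ at the center of the regular disc.  By \eqref{eq:lipschitz}
and the Schwarz lemma, $|\lambda|\le C$ for $|z|\le3/4$.  So $\varphi\le C$
and $\partial_z\partial_{\bar z}|\sigma|^2\ge c$ there.  Consequently
$|\sigma(z_0)|\ge c$ at some point with $|z_0|=1/4$.  Apply the sub-mean-value
inequality for $\varphi$ on $|z-z_0|\le1/2$.  This disc contains $|z|\le1/4$
and lies in $|z|\le3/4$, and the estimate follows.
\end{proof}

\subsection{Excluding invariant vectors}

We need one fact about planar metrics.  The class of weighted planar graphs
has Assouad--Nagata dimension two \cite[Sect.~1.5]{BBE}.  Thus there is an
absolute constant $C_0$ such that, for every $r>0$, the vertex set of such a
graph is covered by three families of sets of diameter at most $C_0r$, with
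distinct sets of the same family more than $r$ apart.  The same holds for a
finite subset of a complete planar hyperbolic surface: joining its points in
pairs by shortest geodesics gives a finite weighted planar graph with the same
distances.  Our use of planarity is in the spirit of Benjamini and Schramm
\cite{BeS}.

\begin{proposition}\label{prop:rigid}
There are $C_g$ and $L$, depending only on $g$, such that if
$e(X)>C_g(b+1)$, then the center $\beta$ of one of the regular discs satisfies
condition \textup{(b)} of Theorem~\ref{thm:recognition}.
\end{proposition}

\begin{proof}
Let $R\ge2$ be a parameter, to be fixed at the end.  The constants $c,C$ do
not depend on $R$, while $C_g\ge e_0$ and $L$ will be chosen in terms of it.

\medskip
\noindent\textbf{Passing to a planar region.}
Let $\widetilde B$ be the universal cover of the compact curve $B$, and let
$S\subset\widetilde B$ be the preimage of $B^\circ$.  Then $S$ is a complete
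planar hyperbolic surface covering $B^\circ$.  Lift $\VV$ and the regular
discs to $S$, and call $\{|z|\le1/4\}$ the \emph{inner part} of a disc.  By
the Schwarz lemma, it lies within distance $1$ of the center in $S$.

Give $B$ an auxiliary conformal metric $h$ of constant curvature.  For
$b\ge2$ take curvature $-1$, so that each lifted inner part also lies within
$h$-distance $1$ of its center.  For $b\le1$ scale $h$ so that this holds and
$B$ has diameter less than $1$.  Let $v_r$ be the area of an $h$-ball of
radius $r$ in $\widetilde B$.  In all cases
\[
 v_4\le Cv_1,\qquad \area_hB\le C(b+1)v_1.
\]
For $w\in\widetilde B$, let $m$ be the number of lifted centers within
$h$-distance $1$ of $w$, and let $W$ be the part of $S$ at $h$-distance less
than $4$ from $w$.  As $w$ ranges over a fundamental domain, the averages of
$m$ and of the hyperbolic area of $W$ are $v_1n/\area_hB$ and
$v_4\area B^\circ/\area_hB$.  By \eqref{eq:count} we can therefore fix $w$
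with
\[
 m\ge c\Bigl(\area W+\frac{e(X)}{b+1}\Bigr).
\]
Choose $C_g$ so large that this forces $m\ge R^2$.  Let $\chi$ be the function
of the $h$-distance from $w$ that equals $1$ on $[0,2]$, vanishes on
$[3,\infty)$, and is linear in between.  By conformal invariance,
$\int_S|d\chi|^2\le C$.

\medskip
\noindent\textbf{Choosing a cluster of discs.}
Apply the planar decomposition, with $r=4R$, to the $m$ centers in the metric
of $S$.  We obtain nonempty clusters $Q_j$ of diameter at most $4C_0R$, more
than $4R$ apart, whose sizes $m_j$ have sum at least $m/3$.  The sets
$W_j=W\cap U_{2R}(Q_j)$ are disjoint.

Let $\psi_j$ be the product of $\chi$ with a $(2/R)$-Lipschitz function
$S\to[0,1]$ that equals $1$ on $U_1(Q_j)$ and vanishes outside $U_R(Q_j)$.
Then $\psi_j$ has compact support in $W_j$ and equals $1$ on the inner parts
of the $m_j$ discs.  Moreover
\[
 \sum_j\int|d\psi_j|^2\le\frac{8\area W}{R^2}+2\int|d\chi|^2
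 \le\frac{Cm}{R^2},
 \qquad \sum_j\area W_j\le Cm.
\]
Hence some index $j$ satisfies
\begin{equation}\label{eq:cluster}
 \area W_j+R^2\int|d\psi_j|^2\le Cm_j.
\end{equation}

\medskip
\noindent\textbf{The contradiction.}
Put $R_1=(4C_0+2)R$ and $L=2R_1+1$.  The set $W_j$ lies in the ball of radius
$R_1$ about a point of $Q_j$.  Let $\beta\in B^\circ$ be the image of that
point, and suppose that a nonzero vector of $\VV_\beta$ is invariant under all
loops of length at most $L$.  Parallel transport along paths of length less
than $R_1+\frac12$ then defines a single-valued real flat section $u$ on the
ball.  Define $\sigma,\varphi,\lambda$ as before.  Lemma~\ref{lem:hodge}
applies on each of the $m_j$ inner parts, since a flat section there extends
to the whole disc.

Choose a smoothly bounded open set $\Omega$, relatively compact in $W_j$,
which contains the support of $\psi_j$ and has no zero of $\sigma$ on its
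boundary.  Fix a smooth probability measure supported in $|z|\le1/4$, and let
$\mu$ be the sum of its copies on the $m_j$ discs.  By Lemma~\ref{lem:hodge},
\[
 \Delta\varphi\ge c\,\mu,\qquad \int(\lambda-\varphi)\,d\mu\le Cm_j.
\]
Solve $-\Delta\eta=\mu$ on $\Omega$ with $\eta=0$ on $\partial\Omega$.  Then
$\eta\ge0$.  Put
\[
 I=\int_\Omega|d\eta|^2=\int\eta\,d\mu .
\]
Green's formula and the inequality $\varphi\le\lambda$ give
\[
 \int_\Omega\eta\,\Delta(\varphi-\lambda)
 =\int(\lambda-\varphi)\,d\mu
  +\int_{\partial\Omega}(\varphi-\lambda)\,|\partial_\nu\eta|
 \le Cm_j .
\]
By \eqref{eq:lipschitz} and \eqref{eq:cluster},
\[
 \int_\Omega\eta\,\Delta\lambda=-\int_\Omega\langle d\eta,d\lambda\rangle
 \le C(Im_j)^{1/2}.
\]
Adding these, we get $cI\le\int\eta\,\Delta\varphi\le Cm_j+C(Im_j)^{1/2}$, and
so $I\le Cm_j$.  But then
\[
 m_j=\int\psi_j\,d\mu=\int_\Omega\langle d\psi_j,d\eta\rangle
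 \le\Bigl(I\int|d\psi_j|^2\Bigr)^{1/2}\le\frac{Cm_j}{R}.
\]
This is impossible once $R$ is larger than a constant depending only on $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $e(X)>C_g(b+1)$, the point $\beta$ of Proposition~\ref{prop:rigid}
satisfies both conditions of Theorem~\ref{thm:recognition}, with $\delta$ and
$L$ depending only on $g$.  So the fiber groups lie in finitely many conjugacy
classes.  By Lemma~\ref{lem:normalizer} they determine the commensurability
classes, and (ii) follows.

For fixed $b$, the remaining surfaces have bounded volume.  They are finite in
number by Proposition~\ref{prop:known}(i), and each has finitely many
fibrations of genus $g$ by Lemma~\ref{lem:normalizer}.  This proves (i).
\end{proof}

\section{Singular fibers and covering families}\label{sec:applications}

Call two fibrations \emph{equivalent} if they become isomorphic after finite
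unramified base changes.

\begin{corollary}\label{cor:singular}
Fix $g$, and consider genus-$g$ fibrations without multiple fibers on ball
quotients.
\begin{enumerate}
\item[\textup{(i)}] Only finitely many surfaces occur with $b=0$.
\item[\textup{(ii)}] There are finitely many equivalence classes with $b=1$.
\item[\textup{(iii)}] There is a constant $C'_g$ such that
$e(X)\le C'_g(b-1)$ whenever $b\ge2$.  In particular there are at most
$C'_g(b-1)$ singular fibers, and finitely many surfaces occur for each such
$b$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $b=0$, then $\Gamma=N$, and (i) follows from Theorem~\ref{thm:main}.

Suppose that two fibrations over bases of positive genus have the same fiber
group $N$.  By Lemma~\ref{lem:normalizer}, $\Gamma_1\cap\Gamma_2$ has finite
index in both lattices.  It contains $N$, so it defines an unramified base
change of each fibration.  The two resulting fibrations of
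$(\Gamma_1\cap\Gamma_2)\backslash\BB$ coincide.  Indeed, the restriction of
one to a smooth fiber of the other is trivial on $\pi_1$, so it lifts to $\CC$
or to the disc and is constant.  This gives (ii).

For $b\ge2$, the ratio $e(X)/(b-1)$ is unchanged by unramified base change, so
it depends only on the conjugacy class of $N$.  By
Theorem~\ref{thm:main}(ii), it is at most $3C_g$ or takes one of finitely many
values.  The last assertions follow from Proposition~\ref{prop:known}(i) and
(iii).
\end{proof}

\begin{corollary}\label{cor:covering}
Fix $g$ and $q_0$.  The ball quotients of irregularity at most $q_0$ that are
covered by curves of geometric genus at most $g$ lie in finitely many
commensurability classes.
\end{corollary}

\begin{proof}
Some component of the Hilbert scheme of $X$ contains uncountably many
irreducible curves $A$ of geometric genus at most $g$.  Then $A^2\ge0$, and
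$K_X\cdot A\le C$ by the Schwarz lemma.  If $A^2>0$, the Hodge index theorem
bounds $K_X^2$, which leaves finitely many surfaces.  If $A^2=0$, the
irreducible members of the family are pairwise disjoint and are the general
fibers of a fibration.  Its fiber genus is at most $g$ and its base genus is
at most $q_0$, so Theorem~\ref{thm:main}(i) applies.
\end{proof}

\section{The case that remains}\label{sec:remaining}

Suppose that infinitely many pairwise incommensurable ball quotients carried
fibrations of the same genus $g$.  By Theorem~\ref{thm:main}, their base
genera would tend to infinity, and all but finitely many would satisfy
\[
 4(g-1)(b-1)\le e(X)\le C_g(b+1).
\]
In this range the planar region in the proof of Proposition~\ref{prop:rigid}
need not contain many regular discs, and the argument gives no contradiction.
We do not know whether such a sequence exists.

\begin{thebibliography}{99}

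\bibitem{Arakelov} S.~Yu. Arakelov, \emph{Families of algebraic curves with
fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971).

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact
complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BSS} R.~\.I. Baykur, A.~I. Stipsicz and Z.~Szab\'o, \emph{Small
Lefschetz fibrations on the BMY line}, arXiv:2610.02261.

\bibitem{BeS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional
limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001).

\bibitem{BiS} I.~Biringer and J.~Souto, \emph{A finiteness theorem for
hyperbolic $3$-manifolds}, J. London Math. Soc. \textbf{84} (2011).

\bibitem{Bishop} E.~Bishop, \emph{Conditions for the analyticity of certain
sets}, Michigan Math. J. \textbf{11} (1964).

\bibitem{BBE} M.~Bonamy, N.~Bousquet, L.~Esperet, C.~Groenland, C.-H. Liu,
F.~Pirot and A.~Scott, \emph{Asymptotic dimension of minor-closed families and
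Assouad--Nagata dimension of surfaces}, J. Eur. Math. Soc. \textbf{26} (2024);
arXiv:2012.02435.

\bibitem{BMR} B.~H. Bowditch, C.~Maclachlan and A.~W. Reid, \emph{Arithmetic
hyperbolic surface bundles}, Math. Ann. \textbf{302} (1995).

\bibitem{Buser} P.~Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.

\bibitem{CKY} D.~Cartwright, V.~Koziarz and S.-K. Yeung, \emph{On the
Cartwright--Steger surface}, J. Algebraic Geom. \textbf{26} (2017).

\bibitem{CKO} F.~Catanese, J.~Keum and K.~Oguiso, \emph{Some remarks on the
universal cover of an open K3 surface}, Math. Ann. \textbf{325} (2003).

\bibitem{CLM} T.~Cheetham-West, H.~Lee and N.~Miller, \emph{Finiteness of
closed arithmetic hyperbolic surface bundles}, arXiv:2609.28188.

\bibitem{Deraux} M.~Deraux, \emph{Forgetful maps between Deligne--Mostow ball
quotients}, Geom. Dedicata \textbf{150} (2011).

\bibitem{DPP} M.~Deraux, J.~R. Parker and J.~Paupert, \emph{New nonarithmetic
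complex hyperbolic lattices II}, Michigan Math. J. \textbf{70} (2021).

\bibitem{GS} P.~Griffiths and W.~Schmid, \emph{Locally homogeneous complex
manifolds}, Acta Math. \textbf{123} (1969).

\bibitem{IS} Y.~Imayoshi and H.~Shiga, \emph{A finiteness theorem for
holomorphic families of Riemann surfaces}, in Holomorphic functions and moduli
II, Springer, 1988.

\bibitem{Liu} K.~Liu, \emph{Geometric height inequalities}, Math. Res. Lett.
\textbf{3} (1996).

\bibitem{Mumford} D.~Mumford, \emph{A remark on Mahler's compactness theorem},
Proc. Amer. Math. Soc. \textbf{28} (1971).

\bibitem{Royden} H.~L. Royden, \emph{Automorphisms and isometries of
Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of
Math. Stud. \textbf{66}, 1971.

\bibitem{Schmid} W.~Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

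\bibitem{Simpson92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ.
Math. IH\'ES \textbf{75} (1992).

\bibitem{Simpson93} C.~Simpson, \emph{Some families of local systems over
smooth projective varieties}, Ann. of Math. \textbf{138} (1993).

\bibitem{Wang} H.-C. Wang, \emph{Topics on totally discontinuous groups}, in
Symmetric spaces, Dekker, 1972.

\bibitem{Weil} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of
Math. \textbf{80} (1964).

\bibitem{Yu} C.~Yu, \emph{A nonarithmetic lattice from a mirror in the
Couwenberg--Heckman--Looijenga construction}, arXiv:2611.00270.

\bibitem{Zev} M.~Zevenbergen, \emph{Arithmetic hyperbolic manifolds with
bounded rank}, arXiv:2610.18841.

\bibitem{Zucker} S.~Zucker, \emph{Hodge theory with degenerating coefficients:
$L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979).

\end{thebibliography}

\end{document}
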